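\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}

\title[Collapsed spaces of dimension three]{Manifold Structure and Stability for Three-Dimensional Collapsed Spaces with Lower Ricci Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every finite $N$, an $\RCD(K,N)$ space which is a generalized three-manifold is a topological three-manifold. It follows that limits of $\RCD(K,N)$ three-manifolds without boundary are topological manifolds, and that the topology is stable when the limit is compact and the dimension does not drop.
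\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lower Ricci bound passes to Gromov--Hausdorff limits, but the topology of the approximating manifolds need not. Consider a limit
\[
(M_i^N,g_i,p_i)\xrightarrow{GH}(X,\dd,\mm,x),\qquad \Ric_{g_i}\ge -(N-1).
\]
Like every finite-dimensional $\RCD$ space, $X$ has an essential dimension $n\le N$ \cite{CN12,BS20}. Naber asked whether, in the collapsed case $n<N$, it must be a manifold near its regular points \cite[Open Problem~3.4]{N20}. This is true for $n=1$ \cite{KL16}. It is also true for $n=2$, by a recent theorem of Bru\`e and Deng \cite{BD26}: every $\RCD(K,N)$ space of essential dimension two is a surface, possibly with boundary.

\medskip
For $n\ge3$ the answer is negative, and the counterexamples are of two kinds. Those of Hupp--Naber--Wang for $n=4$ \cite{HNW25} and of Zhou for $n\ge6$ \cite{Z26} are limits of smooth weighted $n$-manifolds \emph{without boundary}. The three-dimensional ones \cite{Z24} are made by removing more and more balls from a manifold, and they have dense boundary. This leaves open whether, in dimension three, the manifold structure can be lost when no boundary is introduced. Our main result is that it cannot.

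\begin{Thm}[Manifold structure and stability]\label{thm:limit}
Let $(X_i,\dd_i,\mm_i,x_i)$ be $\RCD(K,N)$ spaces, $N<\infty$, which are topological $3$-manifolds without boundary and converge in the pointed measured Gromov--Hausdorff sense to $(X,\dd,\mm,x)$. Let $n$ be the essential dimension of $X$.
\begin{itemize}
\item[(i)] We have $n\le3$, and $X$ is a topological $n$-manifold, possibly with boundary. If $n=3$, the boundary is empty.
\item[(ii)] If $n=3$ and $X$ is compact, then for large $i$ there are homeomorphisms $X_i\to X$ which are $\eps_i$-Gromov--Hausdorff approximations, with $\eps_i\to0$.
\end{itemize}
\end{Thm}

The case $n=2$ of (i) is \cite{BD26}, and the new case is $n=3$. Nothing is assumed about the density of $\mm_i$ with respect to the Hausdorff measure. The following special cases concern smooth objects.

\begin{Cor}\label{cor:smooth}
A pointed Gromov--Hausdorff limit of either of the following kinds of sequences is a topological manifold of dimension at most three, and has no boundary if its dimension is three:
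\begin{itemize}
\item[(a)] complete weighted $3$-manifolds $(M_i,g_i,e^{-f_i}\mathrm{vol})$ without boundary such that $\Ric_{g_i}+\nabla^2f_i-\frac1{N-3}\,df_i\otimes df_i\ge Kg_i$, where $3<N<\infty$;
\item[(b)] complete $N$-manifolds $M_i$ with $\Ric\ge K$, with isometric actions of compact Lie groups $G_i$, such that the orbit diameters tend to zero and each $M_i/G_i$ is a topological $3$-manifold without boundary.
\end{itemize}
\end{Cor}

Indeed, the spaces in (a) and the quotients in (b) are $\RCD(K,N)$; see \cite{GKMS18} for the latter.

\medskip
The examples recalled above show that Theorem~\ref{thm:limit} fails for four-manifolds, and for three-manifolds with boundary.

\subsection{Manifold recognition}
A \emph{generalized $3$-manifold} is a locally compact, finite-dimensional, locally contractible metric space $X$ such that $H_*(X,X\setminus\{x\};\Z)\cong H_*(\R^3,\R^3\setminus\{0\};\Z)$ for all $x$. Such a space may have no manifold point. Most of the paper is devoted to showing that a lower Ricci bound excludes all wildness of this kind.

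\begin{Thm}[Recognition]\label{thm:recog}
An $\RCD(K,N)$ space, $N<\infty$, is a topological $3$-manifold without boundary if and only if it is a generalized $3$-manifold.
\end{Thm}

The spherical suspension of the Poincar\'e homology sphere shows that there is no four-dimensional analogue. We do not classify all $\RCD$ spaces of essential dimension three. In particular, we do not know a purely metric notion of ``empty boundary'' which forces such a space to be an orbifold.

\subsection{Related results}
For noncollapsed sequences of Riemannian $3$-manifolds, Zhu \cite{Zh93} proved that the limit is a generalized manifold. Simon \cite{S12} and Simon--Topping \cite{ST21} proved by Ricci flow that it is a manifold. The closest predecessor of this paper is the work of Bru\`e--Pigati--Semola \cite{BPS24}, which gives recognition and stability for noncollapsed $\RCD(K,3)$ spaces. Their proof uses conical tangent spaces and the open dense manifold part provided by Reifenberg's theorem. Neither is available for $N>3$. Our proof of Theorem~\ref{thm:recog} does not analyze tangent cones, and no manifold point of $X$ is known until its last step. That step is, as in \cite{BPS24}, a theorem of Daverman--Repov\v s \cite{DR92}. We also use the Poincar\'e conjecture, proved by Perelman (see \cite{MT07}).

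\subsection{Strategy of proof}
\begin{itemize}[itemsep=\smallskipamount]
\item[(i)] \emph{Fronts.} Every point lies in a small, strictly mean convex domain. The distance from its complement has no critical points of index one, in a controlled sense. This is a local, nonsmooth form of an argument of Frankel \cite{F66} and Lawson \cite{L70}. Second variations are replaced by contraction of the heat flow, following Mondino--Semola \cite{MS21} and Gigli--Mondino--Semola \cite{GMS23}.
\item[(ii)] \emph{Level surfaces.} In a generalized $3$-manifold, all but countably many level sets of such a function consist of tame surfaces and points. Here we combine (i) with duality, in the manner of Wilder \cite{Wi49}, and with a taming argument of Bing \cite{Bi61}.
\item[(iii)] \emph{Sweeps.} The main new point is that a mean convex domain can be emptied through mean convex domains by removing one arbitrarily small piece at a time. We insert a collar along each of the resulting surfaces, a device used by Daverman--Thickstun \cite{DT06}, and obtain a local resolution of $X$.
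\item[(iv)] \emph{Spheres.} Two nearby surfaces of a sweep differ only in a small ball. After pushing them apart there, we find a small tame sphere around any given point.
\end{itemize}
For Theorem~\ref{thm:limit}, we use (i) once more to show that the spaces $X_i$ are uniformly locally contractible.

\section{Preliminaries}

\subsection{RCD spaces}
Throughout, $(X,\dd,\mm)$ is an $\RCD(K,N)$ space with full support, and we may assume $K\le0$ and $3\le N<\infty$. It is proper, geodesic and finite-dimensional, and small loops contract in small sets \cite{W24}. The essential dimension is lower semicontinuous under convergence \cite{K19}. If it equals one, then $X$ is a $1$-manifold, possibly with boundary \cite{KL16}.

Let $\mu_{y,h}$ be the heat kernel measure at $y$ and time $h$. The Gaussian bounds \cite{JLZ16} give $\mu_{y,h}(X\setminus B_r(y))=o(h)$ for each $r>0$, and by \cite{AGS14}
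\begin{equation}\label{eq:contr}
W_1(\mu_{y,h},\mu_{z,h})\le e^{|K|h}\dd(y,z).
\end{equation}
For $u$ continuous near $y$, extended to a bounded function in any way, we set
\[
\Delta u(y):=\limsup_{h\downarrow0}\frac1h\Big(\int u\,d\mu_{y,h}-u(y)\Big).
\]
By \cite{GMS23}, for continuous $u$ and constant $a$, the inequality $\Delta u\le a$ holds at every point of an open set if and only if it holds there in the sense of distributions, if and only if it holds in the viscosity sense. Laplacian comparison \cite{G15} then gives $C_*=C_*(K,N)$ such that
\begin{equation}\label{eq:lap}
\Delta\big(\dd(\cdot,q)-\lambda\big)_+^2\le C_*\quad\text{on }B_1(q),\text{ for all }q\in X,\ \lambda\ge0 .
\end{equation}

\begin{Lem}\label{lem:two}
Let $u,v$ be continuous near $z_0,z_k$ respectively. Suppose that $(z_0,\dots,z_k)$ is a local minimum point of
\[
u(z_0)+\sum_{j=1}^k\dd(z_{j-1},z_j)+v(z_k),
\]
and let $L$ be the value of the middle sum. Then
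\[
\Delta u(z_0)+|K|L\ \ge\ \Delta(-v)(z_k)\ \ge\ -\Delta v(z_k).
\]
\end{Lem}

\begin{proof}
Gluing optimal couplings in \eqref{eq:contr}, we get random points $Z_j$ with law $\mu_{z_j,h}$ such that $\mathbb E\sum\dd(Z_{j-1},Z_j)\le e^{|K|h}L$. With probability $1-o(h)$, all $Z_j$ are close to $z_j$. Hence
\[
\mathbb E\,u(Z_0)+e^{|K|h}L+\mathbb E\,v(Z_k)\ge u(z_0)+L+v(z_k)-o(h).
\]
This gives the first inequality. The second is immediate from the definition.
\end{proof}

\begin{Lem}\label{lem:point}
If the essential dimension is at least two, then $\mm(B_r(x))=o(r)$ for every $x\in X$.
\end{Lem}

\begin{proof}
Choose $y\ne x$ joined to $x$ by a unique geodesic, of length $D$. For $t\in[1/2,1]$, the $t$-intermediate points between $y$ and $B_r(x)$ form a set of measure at least $c\,\mm(B_r(x))$, by the measure contraction property. This set lies in $\{|\dd(y,\cdot)-tD|<r\}$, so at least $D/(4r)$ of these sets are disjoint. They all lie in $\{\dd(x,\cdot)+\dd(y,\cdot)\le D+2r\}$, which decreases to the geodesic as $r\downarrow0$. The geodesic is $\mm$-null, because $\mm\ll\mathcal H^n$ on the $n$-regular set \cite{KM18}.
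\end{proof}

\subsection{Generalized manifolds}\label{sec:gm}
In this subsection $X$ is a generalized $3$-manifold, hence an ANR. Coefficients are in $\Z/2$ unless stated otherwise, and $\partial$ and $\inte$ applied to subsets of $X$ denote frontier and interior. Applied to surfaces, they have their usual meaning. For $V$ open and $P$ closed we have the duality \cite[Chapter~V]{Br97}
\begin{equation}\label{eq:dual}
\check H^j_c(P\cap V)\cong H_{3-j}(V,V\setminus P),\qquad H_j^{BM}(P\cap V)\cong H^{3-j}(V,V\setminus P).
\end{equation}

An open set $U$ is \emph{$k$-LC at $p\in\partial U$} if each neighborhood $V$ of $p$ contains a neighborhood $V'$ such that all maps $S^j\to U\cap V'$, $0\le j\le k$, are null-homotopic in $U\cap V$. Using reduced homology classes instead, we get the notion of \emph{homologically $k$-LC}. Suppose that $\partial U$ is compact and that $U$ is $k$-LC at all its points. Then the property holds uniformly, and a map of a compact $(k+1)$-dimensional polyhedron into $\overline U$ can be approximated by maps into $U$ \cite{EW42}. If $\overline U$ is compact, approximations of a given accuracy can be taken in a fixed compact subset of $U$, since they can be assembled from finitely many singular simplices.

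A closed set is \emph{$1$-LCC} if sufficiently small loops in its complement, near any of its points, contract in small subsets of the complement. A \emph{resolution} of $X$ is a proper cell-like surjection from a $3$-manifold onto $X$.

\begin{Thm}[Daverman--Repov\v s \cite{DR92}; cf.\ {\cite[Theorem~3.24]{BPS24}}]\label{thm:DR}
Suppose that a generalized $3$-manifold has a resolution, and that each of its points has arbitrarily small neighborhoods whose frontiers are $1$-LCC embedded $2$-spheres. Then it is a topological $3$-manifold.
\end{Thm}

\begin{Lem}\label{lem:surface}
Let $P\subset X$ be compact, and let $X\setminus P$ be homologically $1$-LC at every point of $\partial P$. Let $C$ be a component of $P$ with more than one point. Then $C$ is a homology $3$-manifold with boundary $\partial C=C\cap\partial P$, and $\partial C$ is a closed surface. Moreover, $\inte C$ is dense in $C$, and both $\inte C$ and $X\setminus C$ are $0$-LC at every point of $\partial C$.
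\end{Lem}

\begin{proof}
Since $X$ is locally connected, $\partial C=C\cap\partial P$. Let $p\in\partial C$. By \eqref{eq:dual} and the hypothesis, the local Borel--Moore homology of $P$ at $p$ vanishes in positive degrees. The set $C$ is an intersection of open and closed subsets of $P$. Hence $\check H^j_c(P\cap V)\to\check H^j_c(C\cap V)$ is onto, and the local homology of $C$ injects into that of $P$. In degree zero it vanishes because $\check H^0_c(C\cap V)=0$ whenever $C\not\subset V$. Thus the local homology of $C$ is that of $\R^3$ on $\inte C$ and is zero on $\partial C$. By Mitchell's theorem \cite{Mi90}, in such a space the set where the local homology vanishes is a homology $2$-manifold without boundary. It is therefore a surface \cite[Theorem~V.16.32]{Br97}.

The point $p$ has arbitrarily small connected open neighborhoods $V$ with $V\cap\partial C$ connected. By \eqref{eq:dual}, $V\setminus\partial C$ has at most two components. It meets $X\setminus C$. It also meets $\inte C$, since otherwise $C$ would have local homology in degree two. So $V\setminus C$ and $V\cap\inte C$ are connected and nonempty.
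\end{proof}

In particular, such a set $C$ is locally connected and has connected interior.

\begin{Def}
A \emph{body} is a continuum $C$ as in the conclusion of Lemma~\ref{lem:surface} such that $\inte C$ and $X\setminus C$ are $1$-LC at every point of $\partial C$.
\end{Def}

\section{Fronts}\label{sec:fronts}

This section contains the geometric part of the argument. It makes no assumption on the topology or the dimension of $X$.

\begin{Def}[Front]
Let $c,\ell>0$. A $1$-Lipschitz function $\tau:X\to\R$ is a \emph{$(c,\ell)$-front} if $\{\tau>-\ell\}$ is bounded and, at every $y$ with $|\tau(y)|<\ell$:
\begin{enumerate}
\item $\Delta\tau(y)\le-c$;
\item there is a geodesic from $y$ to $\{\tau=-\ell\}$ along which $\tau$ decreases at unit rate. We call it a \emph{descending geodesic}.
\end{enumerate}
We write $P(\tau):=\{\tau\ge0\}$ and $O(\tau):=\{\tau<0\}$.
\end{Def}

The set $P(\tau)$ is compact, with frontier $\{\tau=0\}$. A front remains one if $c$ or $\ell$ is decreased, and $\tau-t$ is a $(c,\ell-|t|)$-front for $|t|<\ell$. The minimum of two $(c,\ell)$-fronts is a $(c,\ell)$-front.

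\subsection{Existence}

\begin{Pro}\label{pro:hull}
There are $R_0,\eps_0>0$, depending only on $K$ and $N$, with the following property. Let $8r\le R\le\min\{R_0,\diam X/8\}$, and assume
\[
\frac{\mm(B_{2r}(x))}{r}\le\eps_0\,\frac{\mm(B_R(x))}R.
\]
Then there is a closed set $A$ with $X\setminus B_R(x)\subset A\subset X\setminus B_r(x)$ such that $\dd_A:=\dd(\cdot,A)$ satisfies $\Delta\dd_A\le-1$ on $X\setminus A$. In particular, $\dd_A-t$ is a $(1,t)$-front for every $t>0$.
\end{Pro}

\begin{proof}
Balls without a specified center are centered at $x$, and we normalize $\mm(B_R)=1$. We use the basic calculus of perimeters from \cite{Am02}. By the Sobolev inequality \cite{HK00}, there is $C_1=C_1(K,N)$ such that
\begin{equation}\label{eq:iso}
\mm(F)\le\mm(F)^{1-1/N}\le C_1R\Per(F)\qquad\text{for all }F\subset\overline B_R .
\end{equation}
Choose $R_0\le1/2$ with $8C_1R_0\le1$ and $|K|R_0\le1$. Let $E$ minimize $\Per(F)-4\mm(F)$ among the sets with $B_r\subset F\subset\overline B_R$.

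\smallskip\noindent\textbf{Step 1: $E$ stays away from $\partial B_R$.}
Some ball of radius between $r$ and $2r$ has perimeter at most $\mm(B_{2r})/r$. By \eqref{eq:iso}, it follows that $\Per(E)\le2\eps_0/R$ and $\mm(E)\le2C_1\eps_0$. Put $V(s)=\mm(E\setminus B_s)$. For almost every $s\in(R/4,R)$,
\[
\Per(E\cap B_s)+\Per(E\setminus B_s)\le\Per(E)-2V'(s).
\]
Comparing $E$ with $E\cap B_s$, we get $\Per(E\setminus B_s)\le4V-2V'$. With \eqref{eq:iso} this gives $V^{1-1/N}\le-4C_1RV'$. Hence $V(R/2)=0$ if $\eps_0$ is small. Let $A$ be the support of $\mm$ restricted to $X\setminus E$. Then $X\setminus\overline B_{R/2}\subset A\subset X\setminus B_r$.

\smallskip\noindent\textbf{Step 2: the Laplacian bound.}
We adapt the argument of \cite{MS21,GMS23}. Suppose that the bound fails in the viscosity sense at $y_0\notin A$. Subtract a small multiple of $\dd(\cdot,y_0)^2$ from a test function. We obtain a closed ball $\overline B\subset X\setminus A$ centered at $y_0$ and a continuous $\psi\le\dd_A$ on $\overline B$, with equality exactly at $y_0$, such that $\Delta(-\psi)\le1$ in $B$. Set
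\[
\phi(a):=\max_{y\in\overline B}\ \{\psi(y)-\dd(a,y)\}.
\]
This function is $1$-Lipschitz and $\phi\le\dd_A$. The set $A\cap\{\phi=0\}$ consists of the points of $A$ nearest to $y_0$, and for these points $y_0$ is the only maximizer. So this set has an open neighborhood $U\subset B_R\setminus\overline B$ on which all maximizers lie in the open ball $B$. On $U$ the slope of $\phi$ is one, so $|\nabla\phi|=1$ almost everywhere, and Lemma~\ref{lem:two} gives $\Delta(-\phi)\le1+2R|K|\le3$.

Choose $s\in(0,1/2)$ with $A\cap\{\phi\ge-s\}\subset U$. Let $\zeta$ be a Lipschitz cutoff, supported in $U$ and equal to one near this set, and put $v=\zeta\,(\phi+s)_+$. Then $0\le v\le1$, $\int_{X\setminus E}v>0$, and $|\nabla v|=\langle\nabla v,\nabla\phi\rangle$ almost everywhere on $X\setminus E$. Take Lipschitz functions $0\le w_j\le1$ with $w_j\to1_E$ in $L^1$ and $\int|\nabla w_j|\to\Per(E)$. Testing the bound on $\Delta(-\phi)$ with $(1-w_j)v$, we find
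\begin{align*}
\int(1-w_j)|\nabla v|&=\int(1-w_j)\langle\nabla v,\nabla\phi\rangle+o(1)\\
&\le3\int(1-w_j)v+\int v|\nabla w_j|+o(1).
\end{align*}
The gradient of $w_j+(1-w_j)v$ has norm at most $(1-v)|\nabla w_j|+(1-w_j)|\nabla v|$. Hence $1_E+v1_{X\setminus E}$ has total variation at most $\Per(E)+3\int_{X\setminus E}v$. Its superlevel sets are competitors for $E$, so by the coarea formula its total variation is at least $\Per(E)+4\int_{X\setminus E}v$. This is a contradiction.
\end{proof}

\subsection{Absence of critical points of index one}

\begin{Pro}\label{pro:morse}
For all $c,\ell,\eps>0$ there is $\eta=\eta(c,\ell,\eps,K,N)$, with $0<2\eta<\min\{\eps,\ell\}$, such that the following holds. Let $\tau$ be a $(c,\ell)$-front, and let $\sigma$ be a path in $O(\tau)$ with endpoints in $\{\tau<-\eta\}$. Let $V$ be an open set containing $\sigma$ and the $\eps$-neighborhood of $\sigma\cap\{\tau\ge-\eta\}$. Then $\sigma$ is homotopic in $V\cap O(\tau)$, with fixed endpoints, to a path in $\{\tau<-\eta\}$.
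\end{Pro}

Attaching a descending geodesic, we see that every point or loop in $O(\tau)$ can be moved into $\{\tau<-\eta\}$ by a homotopy in $O(\tau)$ that stays in its $2\eps$-neighborhood.

\begin{proof}
Choose $\kappa=c/(2C_*)$, then $\lambda<\min\{\eps,\ell,1\}/6$ with $3|K|\lambda<c$, and then $\eta<\min\{\lambda/4,\kappa\lambda^2/8\}$. Put $W=V\cap O(\tau)$ and $W'=V\cap\{\tau<-\eta\}$. Call a path in $W$ with endpoints in $W'$ \emph{essential} if it is not homotopic in $W$, with fixed endpoints, to a path in $W'$. Since small loops contract in small sets, being essential is both an open and a closed condition among such paths, in the uniform topology.

Assume that $\sigma$ is essential. Cut it into pieces of very small diameter. At each endpoint of a piece which meets $\{\tau\ge-\eta\}$, insert a descending geodesic to the level $-\lambda$, followed by its reverse. This writes $\sigma$ as a product of paths with endpoints in $W'$, and one of them is essential. Replacing its middle piece by a geodesic, we obtain an essential broken geodesic with vertices $a,y,y',b$. Here $\tau(a)=\tau(b)=-\lambda$, the first and last edges are descending geodesics, $y$ is within $\lambda$ of $\sigma\cap\{\tau\ge-\eta\}$, and
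\[
\tau(y)+\dd(y,y')+\tau(y')<0 .
\]
For a path $\gamma$ from $p$ to $q$, of length $L(\gamma)$, put
\[
\mathcal F(\gamma):=\tau(p)+\kappa\,\dd(p,a)^2+L(\gamma)+\tau(q)+\kappa\,\dd(q,b)^2 .
\]
The broken geodesic has $\mathcal F<0$.

Let $\gamma$ be any essential path with $\mathcal F(\gamma)<0$. Since $\tau$ is $1$-Lipschitz,
\[
\mathcal F(\gamma)\ge\tau(p)+L(\gamma)+\tau(q)\ge2\max_\gamma\tau\ge-2\eta .
\]
Hence $\dd(p,a),\dd(q,b)\le\lambda/2$. It follows that $\tau(p),\tau(q)\in[-3\lambda/2,-\lambda/2]$, that $L(\gamma)\le3\lambda$, and that $\gamma\subset\overline B_{9\lambda/2}(y)\subset V$. These bounds and the Arzel\`a--Ascoli theorem give an essential path that minimizes $\mathcal F$ among essential paths.

Take a fine subdivision $z_0,\dots,z_k$ of the minimizer. Every broken geodesic with vertices close to the $z_j$ is essential. So Lemma~\ref{lem:two} applies with $u=\tau+\kappa\,\dd(\cdot,a)^2$ and $v=\tau+\kappa\,\dd(\cdot,b)^2$. Together with \eqref{eq:lap}, it gives
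\[
-3|K|\lambda\le\Delta u(z_0)+\Delta v(z_k)\le-2c+2C_*\kappa=-c,
\]
against the choice of $\lambda$.
\end{proof}

\subsection{Moving a front locally}
For $q\in X$ and $\lambda,\kappa>0$, define
\[
\mathcal Q_q\rho(y):=\inf_{a\in X}\big\{\rho(a)+\kappa\big(\dd(a,q)-\lambda\big)_+^2+\dd(a,y)\big\}.
\]
If $\rho$ is a front, then $\mathcal Q_q\rho$ is $1$-Lipschitz and $\mathcal Q_q\rho\ge\rho$. Equality holds at every point with a descending geodesic that meets $B_\lambda(q)$.

\begin{Lem}\label{lem:bite}
Given $c>c'>0$ and $\ell>0$, the following holds for all sufficiently small $\kappa,\lambda>0$. Let $\rho$ be a $(c,\ell)$-front and let $|\rho(q)+5\lambda|\le\lambda$. Let $\tau$ be a $(c',\lambda)$-front with $\tau\le\rho+\kappa\lambda^2$. Then $\tau':=\min\{\tau,\mathcal Q_q\rho\}$ is a $(c',\lambda)$-front, and $P(\tau)\setminus P(\tau')\subset B_{11\lambda}(q)$.
\end{Lem}

\begin{proof}
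Where $\tau'=\tau$, both conditions for a front are inherited from $\tau$. Suppose that $\tau'(y)<\min\{\tau(y),\lambda\}$, and let $a$ realize the infimum in $\mathcal Q_q\rho(y)$. Since $\rho(a)+\dd(a,y)\ge\rho(y)\ge\tau(y)-\kappa\lambda^2$, we have $\dd(a,q)<2\lambda$. Hence $-8\lambda<\rho(a)<-2\lambda$ and $\dd(a,y)<9\lambda$, so $y\in B_{11\lambda}(q)$. Moreover,
\[
\tau'(a)\le\tau'(y)-\dd(a,y)\le\rho(a)+\kappa\lambda^2\le-\lambda,
\]
so $\tau'$ decreases at unit rate along a geodesic from $y$ to $a$. Finally, Lemma~\ref{lem:two} for the pair $(a,y)$, with $v=-\tau'$, gives $\Delta\tau'(y)\le-c+C_*\kappa+9|K|\lambda\le-c'$.
\end{proof}

\begin{Def}
A \emph{$c$-step} is a pair $(\tau,\rho)$ of $(c,\ell)$-fronts, for some $\ell$, such that $\rho\le\tau\le\rho+\ell/2$.
\end{Def}

For such a pair, the $(c,\ell/2)$-fronts
\begin{equation}\label{eq:interp}
\min\{\tau,\rho+s\},\qquad \ell/2\ge s\ge0,
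\end{equation}
interpolate between $\tau$ and $\rho$, continuously in the uniform norm.

\begin{Pro}[Refinement]\label{pro:refine}
Let $(\tau,\rho)$ be a $c$-step, let $0<c'<c$, and let $\eps>0$. There are $c'$-steps $(\tau_j,\rho_j)$, $1\le j\le k$, with $\tau_j\le\tau$, such that
\[
P(\tau_1)=P(\tau),\qquad P(\rho_j)=P(\tau_{j+1}),\qquad P(\rho_k)=P(\rho),
\]
and $\diam\big(P(\tau_j)\setminus P(\rho_j)\big)<\eps$ for all $j$.
\end{Pro}

\begin{proof}
Take $\kappa\le1/2$ and $\lambda<\min\{1,\eps/22\}$ as in Lemma~\ref{lem:bite} for $c$, $c'$ and $\ell/2$. After subdividing the step by means of \eqref{eq:interp}, we may assume $\tau\le\rho+\kappa\lambda^2$. Cover $\{\rho=-5\lambda\}$ by balls $B_\lambda(q_1),\dots,B_\lambda(q_k)$ which meet this set. Put $\tau_1=\tau$ and $\tau_{j+1}=\rho_j=\min\{\tau_j,\mathcal Q_{q_j}\rho\}$. By Lemma~\ref{lem:bite}, it only remains to check that $P(\rho_k)=P(\rho)$. We have $\rho_k\ge\rho$, with equality where $-5\lambda\le\rho<0$. Where $\rho<-5\lambda$, we have $\rho_k\le\tau<0$.
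\end{proof}

In this construction the numbers $s,\kappa,\lambda$ can be taken rational, and the points $q_j$ can be taken in any dense set.

\section{Level surfaces}

From now until the end of Section~\ref{sec:recog}, $X$ is an $\RCD(K,N)$ space and a generalized $3$-manifold. We fix a countable dense set $X_0\subset X$. Call a front $\tau$ \emph{tame} if $O(\tau)$ is $0$-LC at every point of $\{\tau=0\}$, and every component of $P(\tau)$ is a point or a body.

\begin{Thm}\label{thm:tame}
If $\tau$ is a $(c,\ell)$-front, then $\tau-t$ is tame for all but countably many $t\in(-\ell/2,\ell/2)$.
\end{Thm}

\begin{proof}
Write $O_t=\{\tau<t\}$.

\smallskip\noindent\textbf{Step 1: for all but countably many $t$, the set $O_t$ is homologically $1$-LC along $\{\tau=t\}$.}
Fix $j\in\{0,1\}$, a ball $B$ with center in $X_0$ and rational radius $\eps$, and a rational $t_0$. Let $\eta=\eta(c,\ell/2,\eps,K,N)$. The image $H$ of
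\[
H_j(3B\cap O_{t_0-\eta/2})\to H_j(4B\cap O_{t_0})
\]
is finite-dimensional, since the first set is relatively compact in the second. For $t\in(t_0,t_0+\eta/2)$, the kernel of $H\to H_j(4B\cap O_t)$ increases with $t$, so it jumps only finitely many times. Discard the jumps, for all choices of $j$, $B$ and $t_0$.

Let $t$ be a remaining value and let $\tau(p)=t$. Choose an arbitrarily small $B\ni p$, then $t_0$ with $t\in(t_0,t_0+\eta/2)$, and then $t'>t$ with the same kernel. The point $p$ has a neighborhood $V'$ which contracts in $B\cap O_{t'}$. By Proposition~\ref{pro:morse}, the class in $4B\cap O_t$ of a reduced $j$-cycle of $V'\cap O_t$ comes from $H$. This class vanishes in $4B\cap O_{t'}$, hence already in $4B\cap O_t$.

\smallskip\noindent\textbf{Step 2: homotopy.}
For $q\in X_0$ and $t<\tau(q)$ as in Step~1, let $C_t$ be the component of $\{\tau\ge t\}$ containing $q$. By Lemma~\ref{lem:surface}, $\partial C_t$ is the image of an embedding $f_t$ of one of countably many model surfaces. Every component with more than one point arises in this way from some $q$.

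The maps $f_t$ lie in a separable metric space. So for all but countably many $t$, the map $f_t$ is a uniform limit of maps $f_{t'}$ with $t'\downarrow t$, and also with $t'\uparrow t$. Indeed, if approximation from above fails at $t$, then $t$ is the largest parameter below some rational number for which $f_t$ lies in some given basic open set. The same argument applies from below.

Fix such a $t$, a point $p\in\partial C_t$ and a neighborhood $V$ of $p$. There are a neighborhood $V'\subset V$ of $p$ and a $2$-cell $E$ in the model surface such that $V'\cap\partial C_{t'}\subset f_{t'}(E)\subset V$ whenever $f_{t'}$ is close to $f_t$. Let $g:D^2\to V'$ be a singular disc whose boundary loop misses $C_t$. The sets $C_{t'}$ decrease to $C_t$ as $t'\uparrow t$, so we can choose $t'<t$ as above such that the loop misses $C_{t'}$. Let $\Omega$ be the component of $g^{-1}(X\setminus C_{t'})$ containing $\partial D^2$. Its frontier in $D^2$ is mapped into the cell $f_{t'}(E)$. By Tietze's theorem, we can redefine $g$ on $D^2\setminus\Omega$ with values in this cell. The new disc lies in $V\setminus C_t$. Thus $X\setminus C_t$ is $1$-LC at $p$.

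Since $\inte C_t$ is connected, a loop in $\inte C_t$ lies in $\inte C_{t'}$ for all $t'>t$ close to $t$. The same argument then shows that $\inte C_t$ is $1$-LC at $p$.
\end{proof}

\section{Sweeps and resolutions}\label{sec:sweep}

Fix $x\in X$. In this section we construct a resolution of a neighborhood of $x$.

\subsection{Construction of the sweep}
The essential dimension of $X$ is at least two, so Lemma~\ref{lem:point} and Proposition~\ref{pro:hull} provide a set $A$ and a radius $r$. Let $\mathfrak F$ be the countable family of functions generated from $\dd_A$ by adding rational constants, taking minima, and applying the operators $\mathcal Q_q$ with $q\in X_0$ and $\kappa,\lambda$ rational. By Theorem~\ref{thm:tame}, we can fix $t\in(0,r)$ such that, for every $\phi\in\mathfrak F$,
\begin{equation}\label{eq:generic}
\phi(x)\ne t,\quad\text{and $\phi-t$ is tame if it is a front.}
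\end{equation}
Put $\tau_0=\dd_A-t$, $P_0=P(\tau_0)$ and $O_0=O(\tau_0)$. Let $C_0$ be the component of $P_0$ containing $x$, so that $x\in\inte C_0$.

Call $\tau$ \emph{admissible} if $\tau+t\in\mathfrak F$, $\tau\le\tau_0$, $\tau$ is a $(c,\ell)$-front for some $c>1/2$ and some $\ell$, and:
\begin{itemize}
\item[$(*)$] every point of $O(\tau)$ is joined to $A$ in $O(\tau)$, and every path in $O(\tau)$ with endpoints in $A$ is homotopic in $O(\tau)$, with fixed endpoints, to a path in $O_0$.
\end{itemize}
Property $(*)$ holds for $\tau_0$. It passes from $\tau$ to $\rho$ in any step $(\tau,\rho)$ with $\tau\le\tau_0$. To see this, apply Proposition~\ref{pro:morse} along \eqref{eq:interp}, with $\eta<t$ and with increments smaller than $\eta$.

The fronts $\tau_0-j\delta$, with $\delta\le t/2$ rational, give a finite chain of steps from $P_0$ to the empty set. Apply Proposition~\ref{pro:refine} repeatedly, keeping $c>1/2$. We obtain finite families $\mathcal P_1\subset\mathcal P_2\subset\cdots$ with the following properties. Each $\mathcal P_m$ is totally ordered by inclusion, runs from $P_0$ to $\emptyset$, and consists of sets $P(\tau)$ with $\tau$ admissible. The difference of two consecutive members of $\mathcal P_m$ has diameter less than $1/m$.

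Let $\mathcal C$ be the family of all bodies in $C_0$ which are components of members of $\bigcup_m\mathcal P_m$. It is countable, and any two of its members are nested or disjoint. By \eqref{eq:generic}, the point $x$ lies on the boundary of none of them.

We call a compact surface \emph{planar} if each of its components embeds in $S^2$.

\begin{Lem}\label{lem:planar}
Let $C\subset P_0$ be a body such that $\check H^1(P_0)\to\check H^1(C)$ is onto. Then every compact subsurface of $\partial C$ which contracts in $P_0$ is planar. The hypothesis holds if $C$ is a component of $P(\tau)$ with $\tau$ admissible.
\end{Lem}

\begin{proof}
By Lefschetz duality, the image of $\check H^1(C)$ in $H^1(\partial C)$ is its own annihilator under the cup product. It vanishes on all loops of the subsurface, so it contains their Poincar\'e duals. Hence the mod $2$ intersection form of the subsurface is zero, and the subsurface is planar.

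If $\tau$ is admissible, then $H_1(O(\tau),O_0)=0$ by $(*)$. By \eqref{eq:dual}, the map $\check H^1(P_0)\to\check H^1(P(\tau))$ is onto. So is the restriction from a compact set to any of its components.
\end{proof}

\subsection{The inflated space}
Let $Y\subset X\times[0,1]^{\mathcal C}$ be the closed set of pairs $(y,u)$ such that, for all $C,C'\in\mathcal C$,
\[
u_C>0\Rightarrow y\in C,\qquad y\in\inte C\Rightarrow u_C=1,
\]
\[
C'\subsetneq C\text{ and }u_{C'}>0\ \Rightarrow\ u_C=1 .
\]
Let $\pi:Y\to X$ be the projection, and put $Y^\circ=\pi^{-1}(\inte C_0)$. Fix summable weights $w_C>0$. The bodies containing a given point form a chain, so $(y,u)\mapsto(y,\sum w_Cu_C)$ embeds $Y$ in $X\times\R$. The fiber over $y$ becomes the segment
\[
\Big[\sum\nolimits_{y\in\inte C}w_C,\ \sum\nolimits_{y\in C}w_C\Big].
\]
Thus $\pi$ is a proper cell-like surjection, and $Y$ is connected.

\begin{Pro}\label{pro:resolution}
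The space $Y^\circ$ is a $3$-manifold. In particular, $\inte C_0$ has a resolution.
\end{Pro}

Call $(y,u)\in Y^\circ$ \emph{ordinary} if there are bodies $C'\subset C$ in $\mathcal C$, possibly equal, which coincide in a neighborhood $U$ of $y$ and satisfy $u_C>0$ and $u_{C'}<1$. On the open subset of $\pi^{-1}(U)$ defined by these two inequalities, only the coordinates of the bodies between $C'$ and $C$ vary. This subset is the product of $\partial C\cap U$ with an open interval. So the ordinary points form an open $3$-manifold. Let $Z$ be its complement in $Y^\circ$. All coordinates $u_C$ of a point of $Z$ are $0$ or $1$. The fiber over $x$ is a single point, and it belongs to $Z$.

\begin{Lem}[Key lemma]\label{lem:key}
Let $z=(y,u)\in Z$, let $V_1$ be an open neighborhood of $y$ which contracts in $P_0$, and let $\mathcal D\subset\mathcal C$ be finite. There are a body $C\in\mathcal C$, a finite disjoint union $L\subset C$ of bodies of $\mathcal C$, and a compact surface $\overline G\subset\partial C\cap\partial L$ with interior $G$, such that:
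\begin{itemize}
\item[(i)] $u_C=1$, and $u_{C'}=0$ for each component $C'$ of $L$. Every $D\in\mathcal D$ contains $C$, misses $C$, or lies in $L$.
\item[(ii)] $C$ and $L$ coincide near $\overline G$, and $C\setminus\inte L\subset V_1\cup G$.
\item[(iii)] The surfaces $F_-:=\partial C\setminus G$ and $F_+:=\partial L\setminus G$ are planar, and each component of $F_+$ has at most one boundary circle.
\end{itemize}
The sets $L$ and $G$ may be empty.
\end{Lem}

\begin{proof}
\textbf{Step 1: the limit set.}
Let $P^m$ be the smallest member of $\mathcal P_m$ which has a component $C^m\in\mathcal C$ with $u_{C^m}=1$. Let $P^m_+$ be the next smaller member, and let $N_m$ be the closure of $P^m\setminus P^m_+$. Then $y\in C^{m+1}\subset C^m$ and $P^m_+\subset P^{m+1}_+\subset P^{m+1}\subset P^m$.

Since $C^m$ is locally connected, near each of its points outside $N_m$ it coincides with a component of $P^m_+$. As $z$ is not ordinary, it follows that $y\in N_m$. So the sets $N_m$ shrink to $y$.

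Let $C^\infty=\bigcap_mC^m$, and let $V$ be an open neighborhood of $y$. Choose $k$ with $N_k\subset V$. For $m\ge k$, each component of $C^k\setminus N_k$ is a connected subset of $P^m$, so it lies in $C^m$ or misses it. Finitely many of these components cover $C^k\setminus V$. Hence
\begin{equation}\label{eq:frozen}
C^m\setminus V=C^\infty\setminus V\qquad\text{for all large }m .
\end{equation}
In particular, $S:=\partial C^\infty\setminus\{y\}$ is a surface without boundary, closed in $X\setminus\{y\}$.

\smallskip\noindent\textbf{Step 2: choice of $G$, $C$ and $L$.}
Among the compact subsurfaces $\overline G\subset S$ whose interior $G$ contains $S\setminus V_1$, choose one with the fewest boundary circles. No component of $S\setminus G$ has two boundary circles, since otherwise we could add to $\overline G$ a band joining them.

Choose $V$ with $\overline V\subset V_1\setminus\overline G$, so small that it contains no member of $\mathcal D$. Take $m$ so large that \eqref{eq:frozen} holds, that $N_m\subset V$, and that each $D\in\mathcal D$ is a component of a member of $\mathcal P_m$. Put $C=C^m$, and let $L$ be the union of the components of $P^m_+$ which meet $C\setminus V$. These are finitely many bodies, and $L$ coincides with $C$ near $X\setminus V$. Each of them meets $C^\infty$ and is a connected subset of every $P^{m'}$ with $m'\ge m$. Therefore $L\subset C^\infty$. Now (i) and (ii) follow from the construction, and $F_\pm$ are planar by Lemma~\ref{lem:planar}.

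\smallskip\noindent\textbf{Step 3: a linking argument.}
Suppose that a component of $F_+$ has two boundary circles $\beta_1,\beta_2$. Let $F_1$ be the closure in $X$ of the component of $S\setminus G$ containing $\beta_1$. The mod $2$ fundamental class of the surface $F_1\setminus(\beta_1\cup\{y\})$ extends over $y$ to a Borel--Moore class of $F_1\setminus\beta_1$. By \eqref{eq:dual}, it defines a class
\[
\xi\in H^1(X\setminus\beta_1,X\setminus F_1),
\]
which counts crossings of $F_1$.

Choose a path $\alpha$ in $\inte F_+$ from a point $p_1$ near $\beta_1$ to a point $p_2$ near $\beta_2$. Both points lie in $S\setminus\overline V$, with $p_1\in F_1$ and $p_2\notin F_1$. Using $(*)$ and the $0$-LC properties, build a path $\Lambda$ with endpoints in $A$ as follows. It goes from $A$ to $p_1$ through $X\setminus P^m$, then from $p_1$ to $p_2$ through $\inte L$, very close to $\alpha$, and then back to $A$ through $X\setminus P^m$. Since $F_1\subset\partial C^\infty$ and $\inte L\subset\inte C^\infty$, the path meets $F_1$ only at $p_1$, where it crosses. Thus $\xi(\Lambda)=1$.

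On the other hand, $X\setminus P^m_+$ is $0$-LC along $\alpha$. So a small homotopy, away from $\beta_1$, moves $\Lambda$ into $X\setminus P^m_+$. By $(*)$, it can then be moved into $O_0$ within $X\setminus P^m_+\subset X\setminus\beta_1$. Since $O_0$ misses $F_1$, we get $\xi(\Lambda)=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:resolution}}
All spheres in this proof are bicollared in the manifold $Y^\circ\setminus Z$. Let $z=(y,u)\in Z$.

\smallskip\noindent\textbf{Step 1: a sphere sufficiently close to $z$ bounds a compact set close to $z$.}
Let $U'\subset U$ be small open neighborhoods of $y$, with $U'$ contractible in $U$. By the Vietoris--Begle theorem and \eqref{eq:dual}, the map $\check H^1_c(\pi^{-1}U')\to\check H^1_c(\pi^{-1}U)$ is identified with $H_2(U')\to H_2(U)$, so it is zero. Hence a sphere $\Sigma\subset\pi^{-1}U'$ is the frontier of a compact set $B(\Sigma)\subset\pi^{-1}U$ lying on one side of it. This set is connected, because $Y$ is.

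Fix finitely many $D\in\mathcal C$ and $\theta\in(0,1)$. The set where the coordinate $u_D$ differs from its value at $z$ by exactly $\theta$ projects homeomorphically onto $\partial D$. It misses $\Sigma$ if $\Sigma$ is close to $z$, and none of its components lies over $U$ if $U$ is small. So it misses $B(\Sigma)$. By connectedness, on $B(\Sigma)$ the coordinate $u_D$ stays within $\theta$ of its value at $z$.

\smallskip\noindent\textbf{Step 2: there are arbitrarily small spheres $\Sigma$ with $z\in B(\Sigma)$.}
With the notation of Lemma~\ref{lem:key} and $0<\theta<1/2$, let $Q$ be the set of $(y',u')\in Y$ such that $y'\notin G$, $u'_C\ge1-\theta$, and $u'_{C'}\le\theta$ for all components $C'$ of $L$. By (i) and (ii), the sets $Q$ form a basis of compact neighborhoods of $z$. The frontier of $Q$ consists of ordinary points. It is the union of a copy of $F_-$, a copy of $F_+$, and one annulus over each boundary circle of $\overline G$. By (iii), it is a disjoint union of spheres $\Sigma_j$. The mod $2$ function $1_Q+\sum1_{B(\Sigma_j)}$ does not jump across any of these spheres and vanishes far from $z$. So it vanishes at $z$, and $z\in B(\Sigma_j)$ for some $j$.

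\smallskip\noindent\textbf{Step 3: such a set $B=B(\Sigma)$ is a $3$-cell.}
By Step~2, the compact set $Z\cap B$ is zero-dimensional. Cover it by disjoint small open subsets of $B$. Inside each, cover its part of $Z$ by finitely many sets $B(\Sigma')$. Surgery along innermost discs makes the spheres $\Sigma'$ disjoint. Each old sphere is homologous in $Y^\circ\setminus Z$ to a sum of new ones, so the sets bounded by the new spheres still cover. These sets are small by Step~1 and compactness, and they are nested or disjoint. Keep the maximal ones which meet $Z$.

Repeating this inside each of them, we write $Z\cap B$ as a decreasing intersection of finite disjoint unions of sets bounded by spheres, with diameters tending to zero. The spheres cut $B\setminus Z$ into compact $3$-manifolds with spherical boundary components.

Each such piece $M$ is simply connected. Indeed, let $\widehat M$ be the closed manifold obtained by collapsing each boundary sphere to a point. The quotient map extends to $Y$, and then to an open neighborhood of $Y$ in $X\times\R$ whose fibers over $X$ are intervals. The projection of that neighborhood to $X$ is a homotopy equivalence. Since $\pi(B)$ contracts in $X$, every loop of $M$ is trivial in $\pi_1(\widehat M)=\pi_1(M)$.

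By the Poincar\'e conjecture, each piece is a ball with holes. We may therefore map the pieces, one after the other, onto the corresponding pieces of a nested system of round balls in $\R^3$ with radii tending to zero. This map extends over $Z\cap B$ to a homeomorphism of $B$ onto a ball. \qed

\section{Manifold recognition}\label{sec:recog}

We keep the notation of Section~\ref{sec:sweep}. The spheres found in $Y$ need not project to embedded spheres in $X$, because $F_-$ and $F_+$ may touch. The next lemma separates them.

\begin{Lem}\label{lem:push}
Let $C\in\mathcal C$, let $F\subset\partial C$ be a compact subsurface, and let $W$ be a neighborhood of $F$. There is a body $C^*\subset C$ such that
\[
C\setminus C^*\subset W,\qquad C^*\cap\partial C=\partial C\setminus\inte F,
\]
and $\check H^1(P_0)\to\check H^1(C^*)$ is onto.
\end{Lem}

\begin{proof}
Write $\inte F=\bigcup_{k\ge1}F_k$ with $F_k$ compact. We construct admissible fronts $\sigma_0\ge\sigma_1\ge\cdots$ and bodies $E_0\supset E_1\supset\cdots$, where $E_k$ is a component of $P(\sigma_k)$ and $E_0=C$.

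Given $E_{k-1}$, choose $\eps_k>0$, with $\eps_k\le\eps_{k-1}/2$ if $k>1$, such that:
\begin{itemize}
\item $B_{2\eps_k}(F_k)$ lies in $W$ and misses $\partial C\setminus\inte F$;
\item pairs of points and loops in $X\setminus E_{k-1}$ which lie within $20\eps_k$ of a point of $E_{k-1}$ are null-homotopic in $X\setminus E_{k-1}$, within $1/k$ of that point.
\end{itemize}
Choose also a compact set $T_k\subset\inte E_{k-1}$, containing $T_{k-1}$ in its interior if $k>1$, such that every singular disc in $E_{k-1}$ is $1/k$-close to one in $T_k$.

Now apply Lemma~\ref{lem:bite} finitely many times, with $\lambda\ll\eps_k$ and $\rho=\sigma_{k-1}-s$. Choose the centers $q$ near the level $-5\lambda$, so that the balls $B_\lambda(q)$ are close to $F_k$ and meet a descending geodesic from each point of $F_k\cap\{\sigma_{k-1}=0\}$. For every small rational $s>0$ we obtain an admissible front $\sigma_k$, with constants independent of $s$, such that
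\[
\sigma_{k-1}-s\le\sigma_k\le\sigma_{k-1},\qquad \sigma_k<0\text{ on }F_k,
\]
\[
P(\sigma_{k-1})\setminus P(\sigma_k)\subset B_{\eps_k}(F_k).
\]
Take $s$ smaller than the number $\eta$ given by Proposition~\ref{pro:morse} for $\sigma_k$ and $\eps_k$. Then points and loops of $O(\sigma_k)$ can be moved into $O(\sigma_{k-1})$, inside $O(\sigma_k)$ and within their $2\eps_k$-neighborhoods.

The complement of $\partial E_{k-1}\cap\overline B_{\eps_k}(F_k)$ in $E_{k-1}$ is connected and locally connected. So it contains a continuum which includes $E_{k-1}\setminus B_{2\eps_k}(F_k)$ and a neighborhood of $T_k$. For $s$ small, this continuum lies in $P(\sigma_k)$. Let $E_k$ be the component containing it.

Put $C^*=\bigcap E_k$. The two set relations in the statement hold by construction. The cohomological statement follows from Lemma~\ref{lem:planar} and continuity of \v Cech cohomology. It remains to show that $C^*$ is a body. Let $p\in\partial C^*$.

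Fix $k$, and consider a loop in $X\setminus C^*$ which bounds a disc in $B_{\eps_k}(p)$. It misses $E_m$ for some $m\ge k$. Cutting the disc near the preimage of $E_m$, we are reduced to contracting loops in $B_{\eps_k}(p)\setminus E_m$ which are arbitrarily close to $\partial E_m$. Along $\partial E_m$, the set $X\setminus E_m$ is $1$-LC and $O(\sigma_m)$ is $0$-LC. So small homotopies in $X\setminus E_m$ move these loops into $O(\sigma_m)$. They can then be moved successively into $O(\sigma_{m-1}),\dots,O(\sigma_{k-1})$, staying in $B_{20\eps_k}(p)\setminus C^*$. Finally, they contract in $X\setminus E_{k-1}$ within $1/k$ of $p$. Pairs of points are treated in the same way. Thus $X\setminus C^*$ is $1$-LC at $p$, and Lemma~\ref{lem:surface} applies to $C^*$.

In particular, $\partial C^*$ is a surface. By Tietze's theorem, as in the proof of Theorem~\ref{thm:tame}, a small loop in $\inte C^*$ near $p$ bounds a small disc in $C^*$. For every $k$, this disc is $1/k$-close to a disc in $T_k\subset\inte C^*$. For large $k$, the two boundary loops are joined by a small homotopy in $\inte C^*$. Hence $\inte C^*$ is $1$-LC at $p$.
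\end{proof}

\begin{Pro}\label{pro:spheres}
The point $x$ has arbitrarily small neighborhoods whose frontiers are $1$-LCC embedded $2$-spheres.
\end{Pro}

\begin{proof}
Apply Lemma~\ref{lem:key} to the point over $x$, with $V_1$ small. Since $x$ lies on the boundary of no member of $\mathcal C$, we have $x\in\inte C\setminus L$. Apply Lemma~\ref{lem:push} to each component of $L$ and its part of $F_+$. Choose $\overline W\subset V_1$ so that different components of $F_+$ lie in different components of $\overline W$. We obtain a disjoint union of bodies $L^*\subset L$ with $L^*\cap\partial L=\overline G$.

The compact surface $F_+^*:=\partial L^*\setminus G$ lies in $\overline W$, and its interior lies in $\inte L\subset\inte C$. It is planar by Lemma~\ref{lem:planar}, and each of its components has at most one boundary circle. Hence $\Sigma:=F_-\cup F^*_+$ is a disjoint union of embedded spheres in $V_1$. It is the frontier of the open set $U:=\inte C\setminus L^*$, which contains $x$ and lies on one side of it. By \eqref{eq:dual}, each of the spheres bounds a small compact set. The parity argument in Step~2 of the proof of Proposition~\ref{pro:resolution} shows that one of these sets is a neighborhood of $x$.

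We check that $\Sigma$ is $1$-LCC. Away from the boundary circles of $\overline G$, it coincides locally with the boundary of a body. Let $p$ lie on such a circle. The complement of $\Sigma$ is the disjoint union of the open sets $U$ and $(X\setminus C)\cup G\cup\inte L^*$.

Consider a small loop near $p$ in the second set. Near $p$ the set $G$ is an open half-disc, and $X\setminus C$ and $\inte L^*$ are its two sides. Cut the loop where it passes from one side to the other, and join the cut points in $G$. This writes it as a product of conjugates of small loops, each of which can be pushed into one side. These loops contract, since both sides are $1$-LC at $p$.

A small loop in $U$ bounds a small disc in $X\setminus L^*$. This disc meets $\partial C$ only in a compact subset of $\inte F_-$ near $p$, which lies in a small $2$-cell of $\inte F_-$. By Tietze's theorem, the loop bounds a small disc in $C\setminus L^*$. Since $\inte C$ is $1$-LC, a sufficiently close approximation of this disc lies in $U$.
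\end{proof}

\subsection{Proof of Theorem~\ref{thm:recog}}
A $3$-manifold is a generalized $3$-manifold. Conversely, let $X$ be a generalized $3$-manifold. By Proposition~\ref{pro:resolution}, each point has an open neighborhood which admits a resolution. The point $x$ in Proposition~\ref{pro:spheres} is arbitrary, so Theorem~\ref{thm:DR} applies to this neighborhood. \qed

\section{Limits of three-manifolds}

To apply Theorem~\ref{thm:recog} to a limit, we need uniform local contractibility. We follow the scheme of \cite{Zh93}: asphericity excludes torsion, and noncollapsing excludes short loops of infinite order. Both parts need new proofs in our setting.

\begin{Lem}\label{lem:asph}
Let $X$ be an $\RCD(K,N)$ space which is a $3$-manifold without boundary, and let $A$ be as in Proposition~\ref{pro:hull}. Then each component $W$ of $X\setminus A$ is aspherical. In particular, $\pi_1(W)$ is torsion-free.
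\end{Lem}

\begin{proof}
Let $s>0$ and $W_s=W\cap\{\dd_A<s\}$. Apply Proposition~\ref{pro:morse} with $\eps=s/2$ and $V=W$ to the $(1,s)$-fronts $\dd_A-s-j\eta$, for decreasing $j\ge1$. It shows that every path in $W$ with endpoints in $W_s$ can be deformed into $W_s$. So the preimage $\widetilde W_s$ in the universal cover $\widetilde W$ is connected.

A closed connected surface $\Sigma$ in the $3$-manifold $\widetilde W$ separates it. For small $s$, the set $\widetilde W_s$ misses $\Sigma$, so it lies on one side. From any point on the other side, the lift of a geodesic to $A$ reaches $\Sigma$ within length $R$, while staying over the compact set $W\setminus W_s$. Hence that side has compact closure, and $\Sigma$ bounds. Thus $H_2(\widetilde W;\Z)=0$. Since $\widetilde W$ is noncompact and simply connected, it is contractible.
\end{proof}

\begin{Pro}\label{pro:lgc}
In the setting of Theorem~\ref{thm:limit}, assume that $X$ and all $X_i$ have the same essential dimension $n\ge2$. Then, for all $y_i\to y\in X$ and $R>0$, there is $s>0$ such that $B_s(y_i)$ contracts in $B_R(y_i)$ for all large $i$. Moreover, $X$ is a generalized $3$-manifold.
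\end{Pro}

\begin{proof}
We may assume that $R$ is small. By Lemma~\ref{lem:point} for $X$, Proposition~\ref{pro:hull} applies at $y_i$ for large $i$, with a fixed $r$. So there are aspherical open sets $W_i$ with $B_r(y_i)\subset W_i\subset B_R(y_i)$. It suffices to find $s$ such that all loops in $B_s(y_i)$ contract in $W_i$. Such loops are products of loops at $y_i$ of length at most $3s$. So if no $s$ works, then along a subsequence there are loops $\gamma_i$ at $y_i$, with lengths tending to zero, which have infinite order in $\pi_1(W_i)$.

\smallskip\noindent\textbf{Step 1: completion of a ball.}
By \cite[Lemma~3.1]{MN19}, there are cutoffs $\chi_i$, equal to one on $B_{r/4}(y_i)$ and supported in $B_{r/2}(y_i)$, with uniformly bounded gradient and distributional Laplacian. We use the time change theorem of Han--Sturm \cite{HS19}. If $w$ is bounded and Lipschitz with bounded Laplacian, then multiplying lengths by $e^w$ and the measure by $e^{2w}$ gives an $\RCD(K',N+1)$ space, provided that almost everywhere
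\[
K'\le e^{-2w}\big(K-(N-1)(N-2)|\nabla w|^2-\Delta w\big).
\]
For $w=-\log(\chi_i+\delta)$ with $0<\delta\le1$, we can take $K'$ independent of $i$ and $\delta$. Let $\delta\to0$. By stability of the $\RCD$ condition, the component $Z_i$ of $\{\chi_i>0\}$ containing $y_i$ becomes a complete $\RCD(K',N+1)$ space. It is unchanged on a ball of fixed radius around $y_i$. Therefore $Z_i$, and any limit of the $Z_i$, has essential dimension $n$.

\smallskip\noindent\textbf{Step 2: the contradiction.}
The universal covers $\widetilde Z_i$ are $\RCD(K',N+1)$ \cite{MW19}. Pass to an equivariant limit $(\widetilde Z,\tilde y,\Gamma)$ of these covers and their deck groups, so that $\widetilde Z/\Gamma$ is the limit of the $Z_i$ \cite{FY92}. The essential dimension of $\widetilde Z$ is at most $n$, and $\Gamma$ is a Lie group \cite{GS19,So18}. The orbit of the base point under the powers of $\gamma_i$ is unbounded, and its consecutive points are at distance tending to zero. So $\Gamma\tilde y$ meets every sphere around $\tilde y$, and the identity component $\Gamma^0$ is nontrivial.

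Let $q\in\widetilde Z$ lie over an $n$-regular point of $\widetilde Z/\Gamma$. Blowing up at $q$, we obtain an $\RCD(0,N+1)$ space $T$ of essential dimension at most $n$, and a group $\Gamma'$ with $T/\Gamma'=\R^n$. Lines of $\R^n$ lift to lines of $T$. By the splitting theorem \cite{G13}, the quotient map is the projection of a product $\R^n\times T'$. By dimension, $T'$ is a point, so $\Gamma'$ is trivial. Hence the connected orbit $\Gamma^0q$ is a point. Such points $q$ are dense, so $\Gamma^0$ is trivial. This contradiction proves the first assertion.

\smallskip\noindent\textbf{Step 3: the limit.}
The rest is the argument of \cite{Pe90,GPW90}, which is local. The finite-dimensional space $X$ is locally contractible. On bounded sets, there are continuous Gromov--Hausdorff approximations between $X_i$ and $X$ which are inverse to each other up to homotopies of size tending to zero. So, over any fixed range of small radii $s$ and for $i$ large, the groups $H_j(X,X\setminus\overline B_s(y);\Z)$ interleave with
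\[
H_j(X_i,X_i\setminus\overline B_s(y_i);\Z)\cong\check H^{3-j}(\overline B_s(y_i);\Z).
\]
For $s'\ll s$, uniformly in $i$, restriction from radius $s$ to radius $s'$ is zero if $j\ne3$, and is an isomorphism of infinite cyclic groups if $j=3$. Letting $s\to0$, we see that $X$ has the local homology of $\R^3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}
Each $X_i$ has essential dimension $n_i\ge2$, since it is neither a point nor a $1$-manifold. Apply Proposition~\ref{pro:lgc} to the blow-ups of $X_i$ at a regular point. It shows that $\R^{n_i}$ is a generalized $3$-manifold, so $n_i=3$. By lower semicontinuity, $n\le3$.

If $n\le2$, assertion (i) follows from \cite{KL16,BD26}. If $n=3$, then $X$ is a generalized $3$-manifold by Proposition~\ref{pro:lgc}, and hence a $3$-manifold without boundary by Theorem~\ref{thm:recog}.

Suppose in addition that $X$ is compact. Then $X_i$ is compact for large $i$, and the approximations $X_i\to X$ of Step~3 above are $\delta_i$-homotopy equivalences, with $\delta_i\to0$. By Jakobsche's theorem \cite{J88} and the Poincar\'e conjecture, for each $\eps>0$ there is $\delta>0$ such that every $\delta$-homotopy equivalence from a closed $3$-manifold to the closed $3$-manifold $X$ is $\eps$-close to a homeomorphism. This proves (ii). \qed

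\end{document}
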